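\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mult}{mult}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\bb}{\mathfrak b}
\newcommand{\step}[1]{\medskip\emph{Step #1.}}

\title{Anticanonical volumes of Fano varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that klt Fano varieties of given dimension and Cartier index have bounded anticanonical volume in positive characteristic. The result holds in every dimension, and the bound does not depend on the characteristic.
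\end{abstract}
\maketitle

\section{Introduction}

The ground field $k$ is algebraically closed of characteristic $p>0$.

A bound on the anticanonical volume is the central numerical step in boundedness theorems for Fano varieties. In characteristic zero it was proved for smooth varieties by Koll\'ar, Miyaoka and Mori \cite{KMM}. Hacon, M$^{\rm c}$Kernan and Xu \cite{HMX} treated klt varieties of fixed Cartier index, settling a conjecture of Batyrev, and Birkar \cite{B1,B2} treated $\epsilon$-lc varieties. Birkar \cite{B3} then made the bound explicit for canonical 4-folds, and Bie, Du and Yu \cite{BDY} found its optimal order in $\epsilon$ in every dimension.

These proofs for singular varieties rest on resolution of singularities, vanishing theorems and the minimal model program. Much less is known in positive characteristic. Surfaces were settled by Alexeev \cite{Al}. For 3-folds there are results of Das \cite{Da} and Sato \cite{Sa}, and boundedness in large characteristic is due to J.~Liu and X.~Jiang (see \cite{Ji}). In arbitrary dimension, Luo \cite{Lu} bounds the globally $F$-regular Fano varieties whose global $F$-signature is bounded below.

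We prove the volume part of Batyrev's conjecture with no restriction on the dimension, the characteristic, the Picard number or the $F$-singularities.

\begin{thm}\label{t-vol}
For natural numbers $d,r$ there are natural numbers $V,m$, depending only on $d,r$, with the following property. Let $(X,B)$ be a projective klt pair of dimension $d$ such that $L=-r(K_X+B)$ is an ample Cartier divisor. Then
$$L^d\le V,$$
and $|mL|$ defines a birational map.
\end{thm}

In particular these varieties are birationally bounded. Here klt means that $B\ge 0$ and every prime divisor over $X$ has positive log discrepancy. We do not assume that $X$ has a resolution.

The proof also bounds the singularities of anticanonical divisors.

\begin{thm}\label{t-lct}
There is $t>0$, depending only on $d,r$, such that $(X,B+tD)$ is klt for every $(X,B)$ as in Theorem \ref{t-vol} and every $0\le D\sim_\Q-(K_X+B)$.
\end{thm}

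In characteristic zero this is contained in \cite{B2}. Without a resolution it is not clear in advance that such a $t$ exists even for a single $X$ and a single $D$.

The plan is modelled on the covering families and the connectedness argument of \cite{B1,B3}. If the volume is large, we find a rational fibration with generic fibre of bounded degree, and a valuation on that fibre whose log discrepancy is very small compared with its size. The main step, Proposition \ref{p-min}, replaces this valuation by a divisor of bounded size. That gives a contradiction, because log discrepancies of divisors are at least $1/r$. This step takes the place of resolution in bounded families.

Several ideas come from earlier work. We measure log discrepancies by the Cartier operator, following Canton \cite{Ca}, and produce sections from Frobenius jets, as in \cite{MS}. The fibration comes from a Frobenius version of the gap arguments of \cite{EKL,HK}. Projecting away one variable at a time is used in characteristic zero by Jiao \cite{Jiao} and in \cite{BDY}. There it relies on formulas for tame ramification, and we use Shilov boundaries instead.

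The constants are not made explicit. We do not prove that the varieties themselves form a bounded family, and the $\epsilon$-lc case with unbounded index is not covered.

\section{Proof of results}

We obtain all bounds by contradiction. Fix a sequence of pairs as in Theorem \ref{t-vol}, over varying fields, and a non-principal ultrafilter on the indices. We suppress the index. A quantity is \emph{bounded} if it is bounded on a set of the ultrafilter. The letter $C$ denotes a bounded positive number which may change from line to line. The letter $q$ denotes a power of $p$, and limits in $q$ are taken with the index fixed.

Let $F=k(X)$ and let $\omega$ be a non-zero rational top form of $F/k$. On a normal model $Y$ of $F$, over $k$ or over a subfield of $F$, put $K_Y=\Div\omega$. We regard $L=-r(K_X+B)$ as an actual divisor and sections as rational functions. For $s\in H^0(lL)$ put $D_s=\Div s+lL$.

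The iterated Cartier operator sends $f\omega$ to $\Tr_q(f)\omega$, where $\Tr_q(g^qf)=g\Tr_q(f)$. By duality every $q^{-1}$-linear map $F\to F$ has the form $\Tr_q(f\,\cdot)$, and
\begin{equation}\label{e-dual}
\Tr_q(f\OO_Y(D))\subseteq\OO_Y(D')\iff \Div f-D+qD'+(1-q)K_Y\ge0 .
\end{equation}
Call $f$ a \emph{$q$-splitting} if $\Tr_qf=1$. Then $f^{(Q-1)/(q-1)}$ is a $Q$-splitting for every power $Q$ of $q$. For a real valuation $v$ of $F/k$ put
$$a_\omega(v)=\sup\Big\{\frac{v(f)}{q-1}: q>1,\ f\text{ a $q$-splitting}\Big\},\qquad a(v)=a_\omega(v)+\frac{v(L)}r.$$
Thus $v(\Tr_qg)\ge (v(g)-(q-1)a_\omega(v))/q$, and $a_{h\omega}(v)=a_\omega(v)+v(h)$. By \eqref{e-dual}, $a(\ord_E)$ is the log discrepancy of $E$ with respect to $(X,B)$. It is a positive multiple of $1/r$.

A \emph{norm} on a ring $R$ is a function $N\colon R\to\R\cup\{\infty\}$ with $N(0)=\infty$, $N(1)=0$, $N(f-g)\ge\min\{N(f),N(g)\}$ and $N(fg)\ge N(f)+N(g)$. It is a \emph{semivaluation} if the last inequality is always an equality. Put $N^{sp}(f)=\lim N(f^l)/l$. The semivaluations $w\ge N$ form a compact space, and $N^{sp}(f)=\min_{w\ge N}w(f)$ by \cite[Theorem 1.3.1]{Be}.

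Let $\Sigma$ be either $R$ or, if $R$ is graded, its set of homogeneous elements. By Zorn's lemma there is a minimal closed set $\partial$ of semivaluations $w\ge N$ on which this minimum is attained for every $f\in\Sigma$. We call $\partial$ a Shilov boundary.

\begin{lem}\label{l-peak}
Let $R$ be a domain, $w\in\partial$, and $\phi=g/h$ with $g,h\in\Sigma$ and $w(h)<\infty$. Let $\lambda<w(\phi)$ and $n\ge1$. Then there is $S\in h^2\Sigma$ such that $N^{sp}(S)<\infty$ and
$$N^{sp}(S^n\phi)\ge nN^{sp}(S)+\lambda.$$
\end{lem}
\begin{proof}
Let $W$ be the open neighbourhood of $w$ in $\partial$ where $w'(h)<w(h)+1$ and $w'(\phi)>\lambda$. By minimality there are $S_0\in\Sigma$ with $N^{sp}(S_0)<\infty$ and $\eta>0$ such that $w'(S_0)\ge N^{sp}(S_0)+\eta$ on $\partial\setminus W$. Put $S=S_0^lh^2$. The value $N^{sp}(S_0)$ is attained in $W$, so $N^{sp}(S)\le lN^{sp}(S_0)+2w(h)+2$. The inequality $w'(S^n\phi)\ge nN^{sp}(S)+\lambda$ is clear on $W$. On $\partial\setminus W$ it holds for $l\gg0$.
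\end{proof}

Suppose that $R$ is a localisation of the ring of a normal affine model of $F$ on which $\Div\omega=0$. For a semivaluation $w$ on $R$, define $a_\omega(w)$ using the splittings which are regular at the prime $\{w=\infty\}$. This function is lower semicontinuous. If $R$ is strongly $F$-regular, every non-zero ideal contains a splitting. Then $a_\omega(w)<\infty$ forces $w$ to be a valuation of $F$.

A norm $N$ on $R$ has \emph{shift at most $A$} if, for each $A'>A$ and all $q\gg0$,
$$N(\Tr_qg)\ge N(g)/q-A'\qquad\text{for all }g\in R.$$

\begin{lem}\label{l-shilov}
Let $R$ be as above and strongly $F$-regular, and let $N$ have shift at most $A$. Then for each $h\in R$ there is a valuation $w\ge N$ of $F$ with $w(h)=N^{sp}(h)$ and $a_\omega(w)\le A$.
\end{lem}
\begin{proof}
It is enough to show $a_\omega\le A$ on $\partial$. Otherwise $w(f)>(q-1)A'$ for some $w\in\partial$, some $A'>A$ and some $q$-splitting $f$ regular at $\{w=\infty\}$. Lemma \ref{l-peak} gives $S$ such that $y=S^{q-1}f\in R$ has $N^{sp}(y)\ge(q-1)(N^{sp}(S)+A')$. For powers $Q$ of $q$ we have $S=\Tr_Q(Sy^{(Q-1)/(q-1)})$. Letting $Q\to\infty$ gives $N(S)\ge N^{sp}(S)+A'-A$, which is absurd.
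\end{proof}

Next we attach ideals to a rational fibration. Let $k\subseteq F_0\subseteq F$ be a subfield, algebraically closed in $F$, of transcendence degree $b$. Put
$$R_M=F_0\cdot H^0(X,ML),\qquad R=\bigoplus_{M\ge0}R_MT^M,\qquad \Gamma=\Proj R\subseteq X_{F_0}.$$
Let $Z$ be the normalisation of $\Gamma$. It is a projective model of $F/F_0$ of dimension $n=d-b$. Define $B_Z$ by $K_Z+B_Z=-L/r$. Intersection numbers on $Z$ are taken over $F_0$.

Choose a separating transcendence basis $t_1,\dots,t_b$ of $F_0/k$, and put $z_i=t_i\otimes1-1\otimes t_i$. Completion along the diagonal expands each element of $F_0\otimes_kF$ in $F[[z_1,\dots,z_b]]$. Order the monomials $z^\alpha$ by degree and then lexicographically. Let $I_{\alpha,M}\subseteq R_M$ be the set of coefficients of $z^\alpha$ in those elements of $F_0\otimes H^0(X,ML)$ which have no smaller term. These sets form non-zero homogeneous ideals $I_\alpha$ of $R$, with $I_0=R$ and $I_\alpha I_\beta\subseteq I_{\alpha+\beta}$. Write $I_j=I_{(j,\dots,j)}$.

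\begin{prop}\label{p-fib}
The following hold.
\begin{enumerate}
\item There is a bounded $m\ge 2$ such that $|K_X+mL|$ is birational, and $H^0(K_X+(m-1)qL)$ spans $F$ over $F^q$ for $q\gg0$.
\item There is a subfield $F_0$ for which $n\ge1$ and $L^n\cdot Z$ is bounded. If $b\ge1$, then $\sup\{j/M:I_{j,M}\ne0,\ M\ge 1\}$ is unbounded.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Omega\supset k$ be algebraically closed of infinite transcendence degree. Call a point of $X(\Omega)$ generic if it lies over the generic point of $X$. Let $\varepsilon$ denote the Seshadri constant at such a point. In Steps 1--4 we take a multiple $P$ of $L$ for which both $\varepsilon(P)$ and $1/\varepsilon(P)$ are bounded.

\step1 We begin by comparing orders of vanishing at different points. Choose a bounded $m$ with $(m-1)\varepsilon(P)>2(d+2)$, and put $\HH=H^0(K_X+mP)\otimes\Omega$. For $q\gg0$ the divisors $K_X+(m-1)qP$ and $K_X+mqP$ separate $(d+2)q$-jets at two given generic points. So $H^0(K_X+(m-1)qP)$ spans $F$ over $F^q$. Applying $\Tr_q$ shows that $\HH$ separates $1$-jets at any two generic points, so $\HH$ is birational.

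Since $rK_X\le -L$, products of $l$ elements of $\HH$ become sections of $MP$ after multiplication by one non-zero element of $F$, provided that $r\mid l$, $l\gg0$ and $M\ge ml$. This factor is a unit at all generic points, and we suppress it.

For generic $x$, let $\bb_t(x)$ be the ideal of the regular ring $\Omega\otimes F$ generated by the $h\in\HH$ with $\ord_xh\ge t$. It is defined over $k(x)$. Let $V_t(x)$ be the closure of its zero set in $X_\Omega$. For $q\gg0$ we claim that
\begin{equation}\label{e-root}
s\in H^0(X_\Omega,qP),\quad \ord_xs\ge(t+d)q\quad\Longrightarrow\quad s\in\bb_t(x)^{[q]}.
\end{equation}
Indeed, for $g\in H^0(K_X+(m-1)qP)$, the element $\Tr_q(sg)$ lies in $\HH$ and has order at least $t$ at $x$. These $g$ span $F$ over $F^q$. So every $q^{-1}$-linear endomorphism of $\Omega\otimes F$ sends $s$ into $\bb_t(x)$, which proves \eqref{e-root}.

Let $e\ge m$ be an integer and $t'=2e(t+d)$. Apply \eqref{e-root} to $h^l$ with $l=r\lfloor q/re\rfloor$. We find that
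\begin{equation}\label{e-order}
h\in\HH,\quad\ord_xh\ge t'\quad\Longrightarrow\quad \ord_yh\ge e\ \text{ at each generic }y\in V_t(x).
\end{equation}
In particular $V_e(y)\subseteq V_{t'}(x)$ for such $y$.

\step2 Next we find a subvariety of bounded degree. For each fixed $t$ the number $\dim_xV_t(x)$ is constant on a set of the ultrafilter. Fix $t\ge m$ for which this constant has its largest value $n$. Some curve through $x$ has bounded ratio of $P$-degree to multiplicity at $x$, and it lies in $V_{t'}(x)$ for a bounded $t'$. Hence $n\ge1$. Put $b=d-n$, and let $W$ be an $n$-dimensional component of $V_t(x)$ through $x$.

Let $\OO$ be the local ring at the generic point of $W$. General elements $h_1,\dots,h_b\in\HH$ of order at least $t$ at $x$ generate a reduction $J$ of $\bb_t(x)\OO$. Put $l=r\lfloor q/2rm\rfloor$. For $q\gg0$ we have $\bb_t(x)^{[q]}\OO\subseteq J^{l+1}$. By \eqref{e-root}, the image of $H^0(X_\Omega,qP)$ in $\OO/J^{l+1}$ has dimension at most $Cq^d$.

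Choose $0\ne h_0\in H^0(X,K_X+mP)$. Multiply monomials of degree $l$ in $h_0,\dots,h_b$ by sections of $\lfloor q/3\rfloor P$. Since $h_1,\dots,h_b$ is a regular sequence, the same image has dimension at least
$$C^{-1}\operatorname{length}(\OO/J)\,(P^n\cdot W)\,q^d$$
for $q\gg0$. So $P^n\cdot W$ and $\operatorname{length}(\OO/\bb_t(x)\OO)$ are bounded.

\step3 We show that $W$ is a fibre of a rational map. Let $y$ be generic on $W$ over $\overline{k(x)}$, and let $\gamma$ be an automorphism of $\Omega/k$ taking $x$ to $y$. Let $W'$ be any $n$-dimensional component of $V_t(x)$ through $x$, and let $z$ be generic on $\gamma W'$ over $\overline{k(x,y)}$.

The locus of $z$ over $\overline{k(x)}$ contains $\gamma W'$, hence $y$, hence $W$. By Step 1 it lies in $V_{t'}(x)$ for a bounded $t'$, so its dimension is at most $n$. Therefore $\gamma W'=W$. This proves that $W$ is the only such component, and that it is defined over both $\overline{k(x)}$ and $\overline{k(y)}$. As $y$ is generic on $W$ over $\overline{k(x)}$, the field of definition of $W$ has transcendence degree $d-n=b$.

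That field is generated by the ratios of the Chow coordinates of $W$. The multiple of $W$ occurring in the cycle of $\bb_t(x)$ is bounded and is rational over $k(x)$. So there is a bounded power $\mu$ of $p$, possibly $1$, such that the $\mu$-th powers of those ratios lie in $k(x)$.

Identify $F$ with $k(x)$, and let $F_0$ be the algebraic closure in $F$ of the field generated by these powers. Then $W$ is defined over $F_0^{1/\mu}$ and is the support of $\Gamma_\Omega$. It follows that
$$P^n\cdot Z\le\mu^b\,P^n\cdot W.$$
Thus $P^n\cdot Z$ and the multiplicity $\mu'$ of $\Gamma_\Omega$ are bounded.

\step4 Now suppose $P=L$ and $b\ge1$. We estimate the ideals $I_j$. Fix a large integer $e$. By \eqref{e-order} and the choice of $n$, there is a bounded $t'$ such that $W$ is a component of $V_{t'}(x)$ and $\bb_{t'}(x)$ vanishes to order $e\mu'$ along $W$. So $\bb_{t'}(x)\subseteq(z_1,\dots,z_b)^e$ at a general point $x'$ of $W$.

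Choose $g_1,\dots,g_n\in\HH$ restricting to local parameters of $W$ at $x'$. Let $\mathfrak q$ be the ideal cosupported at $x'$ which is given there by $(z_1,\dots,z_b)^e+(g_1,\dots,g_n)$. Its multiplicity is at least $e^b$. The elements of $\HH$ lying in $\mathfrak q$ have an isolated common zero at $x'$. So $mL-E$ is nef on the blowup of $\mathfrak q$, where $E$ is the exceptional Cartier divisor, and $(m+1)L-E$ is ample.

Hence $H^0(X_\Omega,(m+1)lL)$ surjects onto $\OO_{X_\Omega}/\mathfrak q^l$ for $l\gg0$. Since $(z)^{el}\subseteq\mathfrak q^l$, we get
$$\sum_{|\alpha|<el}\dim_{F_0}I_{\alpha,(m+1)l}\ge C^{-1}e^bl^d.$$
Each summand is at most $Cl^n$ by Step 3. Here and in the rest of this step $C$ is independent of $e$. So at least $C^{-1}(el)^b$ summands are non-zero, and one of these has $\alpha_i\ge C^{-1}el$ for all $i$.

The Hasse derivatives of $F_0$ in the $t_i$ act on $F[[z]]$ as the Hasse derivatives in the $z_i$. Differentiating $\alpha_{i'}$ times in $z_{i'}$ for all $i'\ne i$ shows that $I_\alpha\subseteq I_{(0,\dots,\alpha_i,\dots,0)}$. Put $j=\prod\alpha_i$ and multiply the $(j/\alpha_i)$-th powers of these inclusions. This gives $I_{j,M}\ne0$ with
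$$M=(m+1)lj\sum_i1/\alpha_i\le Cj/e.$$
As $e$ was arbitrary, the supremum in (2) is unbounded.

\step5 It remains to see that we may take $P=L$. Let $\Delta$ be a general complete intersection curve through a generic point. It lies in the smooth locus, and $-K_X\cdot\Delta\ge L\cdot\Delta/r$. Bend and break \cite[II.5.8]{Ko} gives a rational curve through that point of $L$-degree at most $2d\,L\cdot\Delta/(-K_X\cdot\Delta)$. So $\varepsilon(L)\le2dr$.

If $\nu=\lceil1/\varepsilon(L)\rceil$ were unbounded, Steps 1--3 with $P=\nu L$ would bound $P^n\cdot Z$. This is impossible, since $P^n\cdot Z\ge\nu^n$.
\end{proof}

The next result plays the role of adjunction and of the connectedness principle.

\begin{prop}\label{p-val}
Suppose $b,n\ge1$, and let $0\ne u\in I_{j,M}$ with $j\ge1$. Then
\begin{enumerate}
\item $B_Z+\frac1jD_u\ge0$ on $Z$;
\item there are a valuation $v$ of $F/F_0$ and a number $c\ge0$ such that
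$$a(v)+\frac cr\le2,\qquad v(D_u)+Mc\ge j.$$
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1.} We check that the ideals are compatible with the trace. Fix $g\ne0$ and $M_0$ such that $g\in H^0(X,M_0L-\rho K_X)$ for all $0\le\rho<r$. Write $q-1=rl_q+\rho$ with $0\le\rho<r$. We claim that
\begin{equation}\label{e-ideal}
y\in I_{qi+q-1,\ qM'+l_q-M_0}\quad\Longrightarrow\quad\Tr_q(gy)\in I_{i,M'}.
\end{equation}
Since $L\le-rK_X$, formula \eqref{e-dual} shows that $\Tr_q(g\,\cdot)$ maps $H^0(X,(qM'+l_q-M_0)L)$ to $H^0(X,M'L)$. Tensor this map with the trace of $F_0$ defined by $dt_1\wedge\dots\wedge dt_b$. On $F[[z]]$ the resulting map sends $yz^{q\alpha+(q-1,\dots,q-1)}$ to $\Tr_q(gy)z^\alpha$, and it kills the terms with all other exponents. This proves \eqref{e-ideal}.

\step2 We deduce (1). Fix non-zero homogeneous elements $u_1\in I_1$ and $u_2$ in the conductor of $R\subseteq\bigoplus H^0(Z,lL)T^l$. Write $q-1=jl+l'$ with $0\le l'<j$, and put $y=gu_2u^lu_1^{l'}$.

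Apply \eqref{e-ideal} with $i=0$ and $M'\gg0$ to the products of $u_2u^lu_1^{l'}$ with all sections on $Z$ of the appropriate degree. By Serre's theorem these sections generate the Frobenius pushforward of their line bundle. So \eqref{e-dual} gives
$$D_y+(q-1)B_Z+\tfrac\rho rL\ge0.$$
Divide by $q$ and let $q\to\infty$.

\step3 We introduce a norm. On $R$ put $N(f)=\sup\{i:f\in\sum_{i'\ge i}I_{i'}\}$. Multiplicities of divisors are bounded linearly by their degrees, so $N^{sp}$ is finite on non-zero homogeneous elements.

If $y\in I_1$ is homogeneous and $\lambda<N^{sp}(y)$, then
\begin{equation}\label{e-power}
y^l\in I_i\quad\text{for all }0\le i\le\lambda l,\text{ once }l\gg0.
\end{equation}
To see this, write $y^{l_0}$ as a sum of elements of $I_{i_0},\dots,I_{i_1}$ with $i_0>\lambda l_0$. Expand a power of this sum. In each term, some subproduct has total index in $(i-i_1,i]$. At most $i_1$ further factors $y\in I_1$ raise this index to $i$.

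Choose a non-zero homogeneous $g_0\in I_1\cap gT^{M_0}R$ such that $U=\{g_0\ne0\}\subset\Gamma$ is regular and avoids $L$ and $\Div\omega$. Then $R[1/g_0]=\OO(U)[T^{\pm1}]$. Choose $w$ in a Shilov boundary for the homogeneous elements, with $w(g_0)=N^{sp}(g_0)<\infty$. Let $v$ be the induced semivaluation on $\OO(U)$.

\step4 We bound the log discrepancy of $v$. Let $f$ be a $q$-splitting regular at $\{v=\infty\}$, and put $\phi=f^rT^{q-1}$. Suppose $w(\phi)>2r(q-1)$. Write $\phi$ with a homogeneous denominator $h$ such that $g_0\mid h$ and $w(h)<\infty$. Lemma \ref{l-peak} gives a homogeneous $S$ such that $y=S^{r(q-1)}\phi$ lies in $hR$ and
$$N^{sp}(y)>r(q-1)(N^{sp}(S)+2).$$
Let $i=\lfloor N^{sp}(S)\rfloor+1$. For a power $Q$ of $q$ consider
$$y_Q=S^Qf^{(Q-1)/(q-1)}T^{l_Q-M_0}/g.$$
This is $y^{\lfloor(Q-1)/r(q-1)\rfloor}$ times an element of a fixed finite subset of $R[1/y]$. So $y_Q\in I_{Qi+Q-1}$ for $Q\gg0$, by \eqref{e-power}. Now \eqref{e-ideal} gives $S\in I_i$, contradicting $i>N^{sp}(S)$.

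Therefore $a_\omega(v)+w(T)/r\le2$. In particular $v$ is a valuation, and it is trivial on $F_0$ because $w\ge0$. Put $c=w(T)-v(L)$. For $s\in R_l$ we have $w(sT^l)=v(D_s)+lc$. Taking $s$ non-vanishing at the centre of $v$ gives $c\ge0$. Taking $s=u$ gives $v(D_u)+Mc\ge j$.
\end{proof}

We now come to the step that replaces resolution. It does not use the Fano condition. Write $G_w$ for the value group of a valuation $w$.

Let $Z$ be a normal projective model of $F/F_0$ of dimension $n\ge1$. Let $D\ge0$ be an ample Cartier divisor with $D^n$ bounded, and put $U=Z\setminus D$. For $0\ne f\in\OO(U)$ let $\deg f$ be the least integer $l\ge0$ with $\Div f+lD\ge0$. Assume that
\begin{itemize}
\item $U$ is strongly $F$-regular and $-CD\le\Div\omega\le CD$;
\item $x_1,\dots,x_n\in\OO(U)$ is a transcendence basis of $F/F_0$ of bounded degree.
\end{itemize}

\begin{prop}\label{p-min}
Let $\Theta$ be a function, with values in $\R\cup\{\infty\}$, on the valuations $w$ of $F/F_0$ with $w(x_1)=1$. Assume that
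\begin{enumerate}
\item its sublevel sets are compact for pointwise convergence, and $\Theta(w)<\infty$ if and only if $a_\omega(w)<\infty$;
\item $\Theta(w)\in\frac1rG_w$ for divisorial $w$;
\item there is a bounded $C_0\ge1$ such that $\Theta(w)\le\Theta(v)+C_0\kappa$ whenever $\kappa>0$,
$$a_\omega(w)\le a_\omega(v)+\kappa\quad\text{and}\quad w(f)\ge v(f)-\kappa\deg f\ \text{ for all }0\ne f\in\OO(U).$$
\end{enumerate}
Then $\Theta$ attains its minimum at a divisorial valuation $w$ with $[G_w:\Z]$ bounded.
\end{prop}
\begin{proof}
\emph{Step 1.} We set up an induction. Put $F_i=F_0(x_1,\dots,x_i)$. All valuations below are trivial on $F_0$ and take the value $1$ on $x_1$. For a valuation $w'$ of $F_i$, let $\Phi(w')$ be the minimum of $\Theta$ over the extensions of $w'$. We prove by descending induction on $j\ge1$:
\begin{itemize}
\item[$(*_j)$] for every divisorial $w'$ on $F_j$, the value $\Phi(w')$ is attained at a divisorial $w$ with $[G_w:G_{w'}]$ bounded, uniformly in $w'$.
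\end{itemize}
The proposition is $(*_1)$. Statement $(*_n)$ holds because $[F:F_n]$ is bounded. Assume $(*_i)$ for all $i>j$. By (2) there is a bounded integer $C_1$ with
\begin{equation}\label{e-quant}
C_1\Phi(w')\in G_{w'}\quad\text{for divisorial }w'\text{ on }F_i,\ i>j.
\end{equation}

We recall MacLane's description of the extensions of a divisorial valuation $w'$ of $F_i$ to $F_{i+1}=F_i(x)$; see \cite{Ma} and \cite[Chapter 4]{Ru}. Let $P$ be a monic irreducible polynomial over the completion of $F_i$, and let $\mu\in\R$. Among the extensions with $w(P)\ge\mu$ there is one, $w_{P,\mu}$, which is smallest on polynomials. It is continuous in $\mu$, and it extends the Gauss valuation giving $P$ the value $\mu$. For rational $\mu$ it is divisorial. For irrational $\mu$ it is the only extension with $w(P)=\mu$.

A divisorial extension is the end point of a finite chain of segments
$$\{w_{P,\mu}:\mu_P<\mu\le\mu'_P\},$$
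where the $P\in F_i[x]$ have increasing degrees. The first segment has $\deg_xP=1$ and $\mu_P=-\infty$. For each later segment, $w_{P,\mu_P}$ is the end point of the preceding one. The polynomials of degree less than $\deg_x P$ have the following properties.
\begin{itemize}
\item Their values under $w_{P,\mu}$ do not depend on $\mu\ge\mu_P$.
\item These values generate a group $G_P$ with $[G_P:G_{w'}]\le\deg_xP$, which contains $\mu_P$ if $\mu_P$ is finite. The value group of $w_{P,\mu}$ is $G_P+\Z\mu$.
\item Their initial forms span a space of dimension $\deg_xP$ over the graded residue field $\operatorname{gr}F_i$.
\end{itemize}

\step2 We construct families of norms near a valuation. Fix $v$ with $A=a_\omega(v)<\infty$. Let $N$ be a norm on a localisation of $\OO(U)$ containing $F_i$. Call $N$ \emph{$\kappa$-admissible over $F_i$} if
\begin{itemize}
\item $N\le v$, with equality on $F_i$;
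\item $N(f)\ge v(f)-\kappa\deg f$ for $0\ne f\in\OO(U)$;
\item $N$ has shift at most $A+\kappa$.
\end{itemize}
Define the \emph{loss} of $h\ne0$ and the \emph{defect} of $N$ by
$$\ell_N(h)=v(h)-N^{sp}(h),\qquad
\delta(N)=A-\limsup_{q\to\infty}\ \sup_{\Tr_qg\ne0}\Big(\frac{N(g)}q-v(\Tr_qg)\Big).$$

For any norm $N$ on such a ring and any $\alpha,\beta>0$, define a norm by
$$[\alpha v+\beta N](f)=\sup_{f=\sum f_l}\ \min_l\big(\alpha v(f_l)+\beta N(f_l)\big).$$
Its value is $\inf_\tau(\alpha\tau+\beta E(\tau))$, where $E(\tau)=\sup\{N(g):v(f-g)\ge\tau\}$. For one inequality, take for $g$ the sum of the $f_l$ with $v(f_l)<\tau$. For the other, take nearly optimal $g$ at the points $\tau=v(f)+l\eta$ with $\eta$ small, starting with $0$ and ending with $f$, and write $f$ as the sum of their successive differences. In particular this value is concave in $(\alpha,\beta)$. We use two families.

(a) If $N$ is $\kappa$-admissible and $0<\lambda<1$, then $N^\lambda=[(1-\lambda)v+\lambda N]$ is $\lambda\kappa$-admissible, and
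\begin{equation}\label{e-interp}
\delta(N^\lambda)\ge\lambda\,\delta(N).
\end{equation}
The shift and the defect are estimated by applying $\Tr_q$ term by term.

(b) On $\cA=F_i\cdot\OO(U)$, let $\deg'f$ be the least $l\ge0$ with $f\in F_i\cdot H^0(Z,lD)$. The field $F_i$ is spanned over $F_i^qF_0$ by monomials in $x_1,\dots,x_i$ with exponents less than $q$. So \eqref{e-dual} gives $\deg'\Tr_qf\le q^{-1}\deg'f+C$. Cutting by generic hyperplanes gives $h^0(Z,lD)\le(n+1)(lD)^n$. Hence the elements with $\deg'\le C$ form an $F_i$-space of bounded dimension.

If $0\ne P\in F_i[x_{i+1}]$ has bounded degree, both properties also hold on $\cA[1/P]$. There we give $f$ the least degree $l\ge0$ such that $P^lf\in\cA$ and $\deg'(P^lf)\le(1+\deg'P)l$. On either ring, $N_s=[v+s(-\deg')]$ is $Cs$-admissible over $F_i$ for every $s>0$.

In both families the loss of a fixed $h$ is a convex function of the parameter, and it tends to $0$ with the parameter.

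\step3 We record three properties of these norms.

\smallskip
\emph{Moving.} Let $N$ be a member of one of the families, with admissibility constant $\kappa$ as in Step 2, and let $0<\theta<\ell_N(h)$. Some earlier member has loss exactly $\theta$ on $h$. By Lemma \ref{l-shilov} and (3), there is a valuation $w$ with
$$w|_{F_i}=v|_{F_i},\qquad w(h)=v(h)-\theta,\qquad\Theta(w)\le\Theta(v)+C_0\kappa.$$
Suppose $v|_{F_i}$ is divisorial and $h=P^{\pm1}$, with $P\in F_i[x_{i+1}]$ monic and irreducible over the completion. Then
\begin{equation}\label{e-move}
\Phi(w_{P,v(P)\mp\theta})\le\Theta(v)+C_0\kappa.
\end{equation}
This is immediate when $v(P)\mp\theta$ is irrational. The general case follows by (1).

\smallskip
\emph{Counting.} Suppose $\delta(N_s)\le Ks$. Let $h_1,\dots,h_e$ have loss less than $s$ for $N_s$, and suppose their initial forms are linearly independent over $\operatorname{gr}F_i$. Then
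\begin{equation}\label{e-count}
e\le\dim_{F_i}\{f:\deg'f\le K+C\}.
\end{equation}
Indeed, for arbitrarily large $q$ there is $g$ with $S=\Tr_qg\ne0$ and $N_s(g)/q\ge v(S)+A-(K+1)s$. Since $h_lS=\Tr_q(h_l^qg)$, we get $N_s(h_lS)>v(h_lS)-(K+C)s$. Take a decomposition of $h_lS$ showing this inequality. Its terms of value at most $v(h_lS)$ have degree at most $K+C$, and their sum has the same initial form as $h_lS$. The $e$ sums so obtained are independent over $F_i$.

\smallskip
\emph{Extending scalars.} Suppose $v|_{F_{i+1}}=w_{P,\mu}$ is divisorial, with $P\in F_i[x_{i+1}]$. Let $N$ be $\kappa$-admissible over $F_i$, with $\ell_N(P)\le\theta$. On the $F_{i+1}$-span of its ring put
$$N'(f)=\sup\Big\{\min_l\big(v(c_l)+N(f_l)\big):f=\sum c_lf_l,\ c_l\in F_{i+1}\Big\}.$$
Then
\begin{equation}\label{e-span}
N'\text{ is }(\kappa+\theta)\text{-admissible over }F_{i+1},\qquad\delta(N)\le\delta(N')+\theta.
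\end{equation}
To prove this, note that $\operatorname{gr}F_{i+1}$ is spanned over $\operatorname{gr}F_i(P)$ by the initial forms of a finite set $\mathcal B\subset F_i[x_{i+1}]$. So each $c\in F_{i+1}$ is a sum of terms
$$c_1^q\,c_2P^lb_0,\qquad c_1\in F_{i+1},\quad c_2\in F_i,\quad0\le l<q,\quad b_0\in\mathcal B,$$
each of value at least $v(c)$. This holds first modulo elements of larger value. It then holds exactly by Nakayama's lemma, since the valuation ring is an $F$-finite discrete valuation ring.

We have $\Tr_q(c_1^qc_2P^lb_0f)=c_1\Tr_q(c_2P^lb_0f)$ and
$$N(c_2P^lb_0f)\ge v(c_2P^lb_0)+N(f)-q\theta-o(q),$$
uniformly in all the data. Applying these two formulas term by term gives both assertions of \eqref{e-span}.

\step4 Fix a divisorial $w_j$ on $F_j$, and write $x=x_{j+1}$. We show that $\Phi(w_j)$ is the infimum of $\Phi$ over the divisorial extensions of $w_j$ to $F_{j+1}$. Let $v$ compute $\Phi(w_j)$.

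First, $\operatorname{gr}F_j[x]$ has infinite dimension over $\operatorname{gr}F_j$. Otherwise $v$ is discrete on $F_j(x)$, and for some $e$ the polynomials of degree less than $e$ are dense in $F_j[x]$. Since $a_\omega(v)<\infty$, all $q^{-1}$-linear maps are continuous, so all $F^q$-subspaces of $F$ are closed. Hence $x$ has degree at most $e$ over $F^qF_j$ for every $q$. A fixed $p$-power of $x$ then lies in $\bigcap_qF^qF_j$. That field is algebraic over $F_j$, which is a contradiction.

Now fix $s>0$ and take $N_s$ over $F_j$. The ring $\OO(U)$ contains a splitting, so $\delta(N_s)<\infty$. By \eqref{e-count}, some $h\in F_j[x]$ has positive loss. By moving, we get extensions $w$ of $w_j$ with $\Theta(w)\le\Theta(v)+Cs$ whose values $w(h)$ fill an interval.

When $w(h)$ is irrational, $w$ restricts to some $w_{P,\mu}$, where $P$ is a factor of $h$ over the completion. There are finitely many such $P$. For each of them, $w_{P,\mu}(h)$ is a strictly increasing, piecewise linear function of $\mu$ with rational coefficients. Let $w(h)$ tend to a rational number. By (1) we obtain a divisorial extension to $F_{j+1}$ with $\Phi\le\Phi(w_j)+Cs$. Finally let $s\to0$.

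\step5 We choose valuations at which $\Phi$ rises steeply as $\mu$ decreases. Take any divisorial extension $w^0$ of $w_j$ to $F_{j+1}$, with its chain of segments. Lengthen each segment so that its upper end $\mu'_P$ lies in $G_P$. Let $\Phi^*$ be the infimum of $\Phi$ over the points of these segments with rational $\mu$. Thus $\Phi^*\le\Phi(w^0)$.

Let $\theta_{j+1}=1/l!$ with $l\gg0$, and consider the points with $\mu\in\theta_{j+1}\Z$. By (1), $\Phi$ has a minimum on them, attained at finitely many points. Among these choose $w_{j+1}=w_{P_{j+1},\mu_{j+1}}$ to be minimal as a function on polynomials. By \eqref{e-quant}, the inequality
\begin{equation}\label{e-steep}
\Phi(w_{P_i,\mu_i-\theta_i})\ge\Phi(w_i)+\theta_i/C_1
\end{equation}
holds for $i=j+1$. Also $\Phi(w_{j+1})\to\Phi^*$ as $l\to\infty$.

Repeat this construction over $w_{j+1}$, then over $w_{j+2}$, and so on. Each time start from a divisorial extension with the same value of $\Phi$, which exists by induction. We obtain $w_i=w_{P_i,\mu_i}$ on $F_i$ and $\theta_{j+1}\ge\dots\ge\theta_n>0$ satisfying \eqref{e-steep} for all $i>j$. We also obtain a common extension $v$ to $F$ with $\Theta(v)=\Phi(w_i)$ for all $i>j$.

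\step6 We prove that this $v$ has small defect. Put $c=1/(2C_0C_1)$. Take either version of $N_s$ over $F_j$, and choose $s=\theta_{j+1}/C$ so that it is $c\theta_{j+1}$-admissible. We claim that
\begin{equation}\label{e-defect}
\ell_{N_s}(P_{j+1})\le\theta_{j+1},\qquad\delta(N_s)\le Cs.
\end{equation}

Start with $N_{(j+1)}=N_s$. Suppose $N_{(i)}$ is a member of one of the two families which is $c\theta_i$-admissible over $F_{i-1}$. Comparing \eqref{e-move} with \eqref{e-steep} shows that the loss of $P_i$ is at most $\theta_i$. By \eqref{e-span}, the extension $N_{(i)}'$ is $2\theta_i$-admissible over $F_i$. For $i<n$ put $N_{(i+1)}=(N'_{(i)})^\lambda$ with $\lambda=c\theta_{i+1}/2\theta_i$. Then \eqref{e-interp} and \eqref{e-span} give
$$\frac{\delta(N_{(i)})}{\theta_i}\le1+\frac2c\cdot\frac{\delta(N_{(i+1)})}{\theta_{i+1}}.$$
So it is enough to show $\delta(N)\le0$ for the norm $N=N'_{(n)}$, which is defined on all of $F$.

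Take a $q$-splitting $f$ with $v(f)/(q-1)$ close to $A$. By weak approximation choose $S$ with $v(S)=0$ and with very large value at the other extensions of $w_n$. Then $v$ gives $y=S^{q-1}f$ the least value among all extensions. The minimal polynomial of $y$ over $F_n$ shows that $N(y^l)\ge l\,v(y)-O(1)$. The identities $\Tr_Q(Sy^{(Q-1)/(q-1)})=S$ now give $\delta(N)\le A-v(f)/(q-1)$. This proves \eqref{e-defect}.

\step7 We bound the degree of $P=P_{j+1}$ and the growth of $\Phi$ on its segment. Use $N_s$ on $\cA$. By \eqref{e-defect}, every valuation $w\ge N_s$ has $w(P)\ge\mu_{j+1}-\theta_{j+1}\ge\mu_P$. By Step 1 and Lemma \ref{l-shilov}, polynomials of degree less than $\deg_xP$ therefore have no loss. So $\deg_xP$ is bounded, by \eqref{e-count}.

We may now use $N_s$ on $\cA[1/P]$. The powers of $P$ have independent initial forms. So \eqref{e-count} and \eqref{e-defect} show that both $P$ and $P^{-1}$ have loss at least $s/C$. By convexity their losses for $N_{s'}$ are at least $s'/C$ for every $s'\ge s$. Hence \eqref{e-move} gives
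$$\Phi(w_{P,\mu})\le\Phi(w_{j+1})+C(|\mu-\mu_{j+1}|+\theta_{j+1})\qquad\text{for all }\mu.$$
Let $l\to\infty$ in Step 5. Along a subsequence $P$ is constant, and $\mu_{j+1}$ converges to some $\mu^*$ by (1). We conclude that
\begin{equation}\label{e-lip}
0\le\Phi(w_{P,\mu})-\Phi^*\le C|\mu-\mu^*|\qquad\text{for rational }\mu\in[\mu_P,\mu'_P].
\end{equation}

\step8 We finish by Diophantine approximation. Write $G_P=\gamma\Z$ with $\gamma>0$, and consider
$$\xi=(\mu^*/\gamma,\,-C_1\Phi^*/\gamma)\in(\R/\Z)^2.$$
Put $\eta=1/(4CC_1)$, with $C\ge1$ as in \eqref{e-lip}. Let $e>0$ and $e'$ be integers with $|e'-e\mu^*/\gamma|<\eta$. The finite ends of the segment lie in $\gamma\Z$, so $\mu=\gamma e'/e$ belongs to $[\mu_P,\mu'_P]$. By \eqref{e-quant} and \eqref{e-lip}, the second coordinate of $e\xi$ is represented by
$$C_1e(\Phi(w_{P,\mu})-\Phi^*)/\gamma\in[0,\tfrac14].$$

The closure of the positive multiples of $\xi$ is a group. We have just seen that its points with first coordinate in $(-\eta,\eta)$ have second coordinate in $[0,\frac14]$. Since the group is stable under negation, that second coordinate is zero. Therefore $\Phi(w_{P,\mu})=\Phi^*$ for all such $e,e'$.

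By Dirichlet's theorem we may take $e$ bounded. Then $w_{P,\mu}$ has ramification index at most $e\deg_xP$ over $w_j$, and $\Phi(w_{P,\mu})\le\Phi(w^0)$. By \eqref{e-quant}, the values of $\Phi$ on divisorial extensions of bounded ramification lie in a discrete group. By Step 4, one of these extensions computes $\Phi(w_j)$. Applying $(*_{j+1})$ to it proves $(*_j)$.
\end{proof}

We return to the Fano pair and its fibre $(Z,B_Z)$. The case $F_0=k$ and $Z=X$ is allowed.

\begin{prop}\label{p-alpha}
Suppose $n\ge1$, $B_Z\ge0$, and $L^n\cdot Z$ is bounded. Then
$$v(D_u)\le CM\,a(v)$$
for all $M\ge1$, all $0\ne u\in H^0(Z,ML)$ and all valuations $v$ of $F/F_0$.
\end{prop}
\begin{proof}
\emph{Step 1.} We choose a new form and a splitting for it. Since $B_Z\ge0$, a product of $r$ sections of $K_Z+lL$ is a section of $(rl-1)L$. The same holds on $X$. The coefficients of $B_Z$ are less than $1$, so it follows that $H^0(X,K_X+lL)\subseteq H^0(Z,K_Z+lL)$. By Proposition \ref{p-fib}(1), there is a bounded $l\ge m+1$ such that $|lL|$ is birational. Fix $0\ne s_0\in H^0(Z,lL)$.

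Take $q\gg0$ and put $e=\lfloor q/M\rfloor$. Choose a non-zero section $g$ of $(2q-eM)L$ vanishing on the non-regular locus of $Z$. The sections of $K_Z+(l-2)qL$ span $F$ over $F^q$. So for one of them, say $h$,
$$S=\Tr_q(u^egh)\in H^0(Z,K_Z+lL)$$
is non-zero. Put
$$\omega'=\frac S{s_0}\omega,\qquad D_0=D_{S^r}+D_{s_0},\qquad f=\frac{u^egh}{Ss_0^{q-1}}.$$
Then $-D_0\le\Div\omega'\le D_0$, and $f$ is a $q$-splitting for $\omega'$. Moreover
$$\Div f=eD_u+D_g+\tfrac1rD_{h^r}-\tfrac1rD_{S^r}-(q-1)D_{s_0}.$$
So $f$ is regular on $Z\setminus D_0$ and vanishes on the non-regular locus there. An $F$-finite domain is strongly $F$-regular if it becomes regular after inverting an element which some $q^{-1}$-linear map sends to $1$ \cite[Theorem 3.3]{HH}. Hence $Z\setminus D_0$ is strongly $F$-regular.

For every valuation $w$ of $F/F_0$ we have
\begin{equation}\label{e-disc}
a(w)=a_{\omega'}(w)+w(D_{s_0})-\tfrac1rw(D_{S^r})\ \ge\ \frac{w(D_u)}{2M}-3w(D_0),
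\end{equation}
where the inequality comes from the splitting $f$. It therefore suffices to prove $v(D_0)\le Ca(v)$ when $v(D_0)>0$.

\step2 We replace $D_0$ by a rational function. Choose a generically finite map $Z\dashrightarrow\PP^n_{F_0}$ given by sections of $lL$. Let $\pi\colon Y\to\PP^n$ be the normalisation in $F$. Pull $D_0$ back to a common model and push it down to a divisor $D_Y$ on $Y$. Then $E=\pi_*D_Y$ is an effective integral divisor of bounded degree, and $D_Y\le\pi^*E$.

Sections of multiples of $D_0$ are sections of the same multiples of $\pi^*E$. Since $D_0$ is ample, $v(D_0)\le v(E)$. So the equation $x_1$ of $E$ in a suitable standard chart has $v(x_1)\ge v(D_0)>0$. It is transcendental over $F_0$, and it is a ratio of sections of a bounded multiple of $L$.

Complete $x_1$ to a transcendence basis $x_1,\dots,x_n$ using coordinates of $\PP^n$. Choose $D\ge D_0$ in $|l'L|$, with $l'$ bounded, such that $\Div x_i+D\ge0$ for all $i$. Put $U=Z\setminus D$, and rescale $v$ so that $v(x_1)=1$.

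\step3 We apply Proposition \ref{p-min} with the form $\omega'$. Fix an integer $\tau\ge v(D)$ and put
$$\Theta(w)=a(w)+4\max\{0,w(D)-\tau\}.$$
Condition (2) holds because $L$ and $D$ are Cartier.

We can write $l'(rD_{s_0}-D_{S^r})=D+\Div g_0$, where $g_0$ and $1/g_0$ lie in $\OO(U)$ and have bounded degree. Hence
$$a(w)=a_{\omega'}(w)+\frac{w(D)+w(g_0)}{rl'},\qquad w(D)=\sup_{\deg y>0}\frac{-w(y)}{\deg y}.$$
These formulas give condition (3).

They also extend $\Theta$ to a lower semicontinuous function on semivaluations of $\OO(U)$, which is infinite at those that are not valuations. By \eqref{e-disc}, $\Theta(w)\ge w(D)-4\tau$. Semivaluations with $w(D)$ bounded above form a compact space, so condition (1) holds too.

We obtain a prime divisor $E'$ over $Z$ with $0<\ord_{E'}x_1\le C$ and
$$a(v)=\Theta(v)\ge\frac{a(\ord_{E'})}{\ord_{E'}x_1}\ge\frac1{rC}.$$
Since $v(D_0)\le1$, this completes the proof.
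\end{proof}

\begin{proof}[Proof of Theorem \ref{t-vol}]
Birationality follows from Proposition \ref{p-fib}(1), because products of $r$ sections of $K_X+mL$ are sections of $(rm-1)L$.

Suppose $L^d$ is unbounded, and take $F_0$ from Proposition \ref{p-fib}(2). Then $b\ge1$, since otherwise $Z=X$. Choose $0\ne u\in I_{j,M}$ with $j/M$ unbounded.

The coefficients of $B_Z$ lie in $\frac1r\Z$. If one of them were negative, Proposition \ref{p-val}(1) would give
$$\frac Mj\,L^n\cdot Z=\frac1jL^{n-1}\cdot D_u\ge\frac1r,$$
which is impossible. So $B_Z\ge0$, and Proposition \ref{p-alpha} applies.

Take $v$ and $c$ from Proposition \ref{p-val}(2). Proposition \ref{p-alpha} shows that $a(v)\ge0$, hence $c\le2r$. Also $a(v)\le2$. Therefore
$$j\le v(D_u)+Mc\le(2C+2r)M.$$
This contradicts the choice of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-lct}]
By Theorem \ref{t-vol} we can apply Proposition \ref{p-alpha} with $Z=X$. Write $D=D_u/rM$ with $u\in H^0(X,ML)$. Then $\ord_ED\le(C/r)\,a(\ord_E)$ for every prime divisor $E$ over $X$. So $(X,B+tD)$ is klt for $0<t<r/C$.
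\end{proof}

\end{document}
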